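# The P=C conjecture for del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the perverse filtration equals the Chern filtration on the whole cohomology of the fine moduli spaces of one-dimensional sheaves of ample class on a del Pezzo surface. For $\mathbb P^2$ this is the conjecture of Kononov–Lim–Moreira–Pi. In particular, the perverse filtration is multiplicative. One inclusion adapts the equivariant method of Wang–Wang–Yu. The other follows from a sharp bound on the Chern degree of the diagonal, obtained by restricting sheaves to an anticanonical elliptic curve.

## 1. Introduction

We work over $\mathbb C$. Cohomology has rational coefficients unless stated otherwise.

Let $S$ be a del Pezzo surface with a polarization $L$, let $\beta$ be an ample class, and let $\chi\in\mathbb Z$. Let $M$ be the moduli space of pure one-dimensional sheaves $F$ with $c_1(F)=\beta$ and $\chi(F)=\chi$ that are semistable for the slope $\mu(F)=\chi(F)/(L\cdot c_1(F))$. We assume that all these sheaves are stable and that there is a universal sheaf $\mathbb F$ on $M\times S$. This holds, for example, if $\gcd(L\cdot\beta,\chi)=1$. Put
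$$w=-K_S\cdot\beta,\qquad g=p_a(\beta),\qquad m=\beta^2+1=2g-1+w .$$
The Fitting support defines a morphism $h:M\to B=|\beta|$.

For a proper morphism $\varphi:X\to T$, the *perverse filtration* is
$$P_kH^*(X)=\operatorname{im}\big(H^*(T,{}^p\tau_{\le\dim T+k}R\varphi_*\mathbb Q)\to H^*(X)\big).$$
We write $P_k$ for the filtration of $H^*(M)$ defined by $h$. The *tautological classes* are
$$c_k(\gamma)=\int_S\gamma\cdot \mathrm{ch}^\alpha_{k+1},\qquad \mathrm{ch}^\alpha=\mathrm{ch}(\mathbb F)e^\alpha,\quad k\ge0,\quad\gamma\in H^*(S),$$
where $\alpha\in H^2(M\times S)$ is a normalizing class (see §2). The *Chern filtration* $C_k$ is spanned by the monomials $\prod c_{k_i}(\gamma_i)$ whose *Chern degree* $\sum k_i$ is at most $k$.

**Main Theorem.** *For every $k$, we have $P_kH^*(M)=C_kH^*(M)$.*

### Previous results

For $S=\mathbb P^2$ and curves of degree $d$, the equality was conjectured on $H^{\le 2d-4}$ by Kononov–Pi–Shen [KPS]. It was conjectured on all of $H^*(M)$ by Kononov–Lim–Moreira–Pi [KLMP, Conjecture 6.6], as a compact Fano analogue of $P=W$. To my knowledge, the best previous results are these.

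- For $\mathbb P^2$ the full statement holds when $d\le5$ [KLMP].
- For $\mathbb P^2$, Yuan [Y2] proved it on $H^{\le4}$, and Maulik–Shen–Yin [MSY, Theorem 0.6] proved $C_k\subset P_k$ on $H^{\le2d-4}$.
- Pi–Shen–Si–Zhang [PSSZ] proved equality on $H^{\le 2d-4}$ for $\mathbb P^2$, and in an analogous low range for every del Pezzo surface. They call the statement for the total cohomology "wide open" and suggest its extension to del Pezzo surfaces.

For comparison, the cohomology for $\mathbb P^2$ extends up to degree $2d^2+2$. The Main Theorem removes the restrictions on both $d$ and the cohomological degree. We do not treat the stacky variant for non-coprime $(d,\chi)$.

### Method

We prove two statements.

**Theorem A.** *For all $i,k,\gamma$, we have $c_k(\gamma)\cdot P_i\subset P_{i+k}$.*

**Theorem B.** *The class $\Delta\in H^{2m}(M\times M)$ of the diagonal lies in $\sum_iC_i\otimes C_{2g-i}$.*

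Theorem A uses the key idea of Wang–Wang–Yu [WWY]. They regard the perverse truncations as a filtered module over the homology algebra of a group scheme. They then combine Ngô's freeness [N, §7] with stalk bounds and a dimension inequality. Their theorem concerns pullbacks between fibrations with $\dim X=2\dim T$, a condition that fails here when $w\geq2$. In §3 we prove a dual version, for integrals of equivariant classes, without that condition. In §4 we apply it to a theta group acting on a Hecke correspondence.

Theorem B is proved in §5, independently of Theorem A. The classical formula for $\Delta$ has Chern degree $m$. We lower this by $w-1$ using relations that come from Quot schemes on an elliptic curve. We evaluate these relations by the localization method of Marian–Oprea [MO].

## 2. Standard facts and deduction of the Main Theorem

We use the following known results.

**(F1)** $M$ is smooth, projective and irreducible of dimension $m$, and all fibres of $h$ have dimension $g$ ([MS, §2], [Y1]). The general fibre is a Jacobian, so $h_*\mathcal O_M=\mathcal O_B$.

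**(F2)** For $F_1,F_2\in M$, stability gives $\operatorname{Ext}^2(F_1,F_2)=0$. The class $V=-R\mathrm{Hom}(\mathbb F_1,\mathbb F_2)$ on $M\times M$ has rank $m-1$, and $\Delta=c_m(V)$. Hence the tautological classes generate $H^*(M)$, and $H^{\rm odd}(M)=0$ ([ES], [Be]).

**(F3)** Let $\varphi:X\to T$ be a morphism of smooth irreducible projective varieties whose fibres all have dimension $\rho=\dim X-\dim T$. Then
$$R\varphi_*\mathbb Q\cong\bigoplus_{i=0}^{2\rho}\mathcal P_i[-\dim T-i]$$
with $\mathcal P_i$ perverse, and powers of an ample class give isomorphisms $\mathcal P_{\rho-i}\cong\mathcal P_{\rho+i}$. Under Poincaré duality, $P_k=(P_{2\rho-1-k})^\perp$ ([BBD], [dCM]).

**(F4)** The identity component $J\to B$ of the relative Picard space of the universal curve is a smooth commutative group of finite type with connected fibres. It acts on $M$ by tensor product [MS, §2]. It is separated: ample divisors are 1-connected, so on them a numerically trivial line bundle with a nonzero section is trivial.

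**(F5)** A family of integral curves on $S$ of class $\beta'$ and geometric genus $a'$ has dimension at most $-K_S\cdot\beta'+a'-1$. Indeed, its tangent space at a general member injects into the sections of the normal sheaf of the normalization $\nu$ modulo torsion [ACG, Ch. XXI], and this is a subsheaf of $\omega\otimes\nu^*K_S^{-1}$.

For $\Gamma\in B$, let $a(\Gamma)$ be the sum of the geometric genera of the components of $\Gamma_{\rm red}$. Summing (F5) over the components gives
$$\dim\{\Gamma\in B:a(\Gamma)=c\}\le c+w-1.\tag{1}$$

### Normalization

Let $\xi=h^*c_1(\mathcal O_B(1))$. Then $\mathrm{ch}_1(\mathbb F)=\beta+\xi$, so $\xi=c_0(\mathrm{pt})\in C_0$. Call $\alpha$ *admissible* if $c^\alpha_1(D)\in\mathbb Q\xi$ for some $D\in H^2(S)$ with $D\cdot\beta\ne0$. The normalizations of [KPS], [KLMP] and [PSSZ] are admissible.

All admissible classes define the same filtration (compare [PSSZ, §1.2]). To see this, let $\alpha$ and $\alpha'=\alpha+\alpha_S+\alpha_M$ be admissible, with $\alpha_S\in H^2(S)$ and $\alpha_M\in H^2(M)$. The identity
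$$c_1^{\alpha'}(D)=c_1^\alpha(D)+(D\cdot\beta)\alpha_M+(D\cdot\alpha_S)\xi$$
shows that $\alpha_M\in C_1^\alpha$. Expanding $e^{\alpha_S+\alpha_M}$ gives $C_\bullet^{\alpha'}\subset C_\bullet^\alpha$. Equality follows by symmetry.

Fix a very ample divisor $H$, and put
$$n_H=H\cdot\beta,\qquad\mathcal D=\det R\Gamma(\mathbb F)\otimes\det R\Gamma(\mathbb F(-H))^{-1}\in\operatorname{Pic}M .$$
From now on $\alpha=-c_1(\mathcal D)/n_H\in H^2(M)$. By Grothendieck–Riemann–Roch, it is admissible with $D=H$.

### Theorems A and B imply the Main Theorem

Since $1\in P_0$, Theorem A gives $C_k\subset P_k$.

By Theorem B, write $\Delta=\sum_s x_s\otimes x_s'$ with $x_s\in C_{i_s}$ and $x'_s\in C_{2g-i_s}$. Every $x\in P_k$ satisfies
$$x=\sum_s\Big(\int_Mx\,x_s\Big)x_s' .$$
Since $x_s\in P_{i_s}$, (F3) shows that only terms with $k+i_s\ge2g$ contribute. For these terms $x'_s\in C_k$. Hence $P_k\subset C_k$. ∎

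**Corollary.**

1. *The perverse filtration is multiplicative: $P_i\cdot P_j\subset P_{i+j}$.*
2. *We have $C_{2g}=H^*(M)$, and every tautological monomial of Chern degree less than $2g$ has integral zero.*
3. *The $i$-th power of an ample class gives an isomorphism $\mathrm{gr}^C_{g-i}H^s\cong\mathrm{gr}^C_{g+i}H^{s+2i}$.*
4. *The refined BPS number $\dim\mathrm{gr}^P_iH^s(M)$ is the rank of the intersection pairing between tautological monomials of degree $s$ and Chern degree $i$, and those of degree $2m-s$ and Chern degree $2g-i$.*

*Proof.* The filtration $C_\bullet$ is multiplicative by definition. The remaining assertions follow from the Main Theorem and (F3). ∎

## 3. A vanishing theorem for equivariant classes

In this section a *group* is a smooth separated group algebraic space of finite type with connected fibres.

Let $\varphi:X\to T$ be as in (F3), let a group $G\to T$ act on $X$, and let $\theta\in H^2(X)$. Let $f:Y\to T$ be a morphism from a projective variety. Let $Q\to Y$ be a group with nilpotent fibres, equipped with a homomorphism $Q\to f^*G$.

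Each $Q_y$ retracts onto a compact torus, so $H_*(Q_y)=\Lambda H_1(Q_y)$. Pulling back by the action and taking the slant product with $\gamma\in H_1(Q_y)$ defines a derivation $\iota_\gamma$ of degree $-1$ on $H^*(X_{f(y)})$.

**Proposition 3.1.** *Suppose there are a constructible function $a:Y\to\mathbb Z_{\ge0}$ and an integer $\kappa$ with the following properties.*

*(a) For each $y$ there are a subspace $A\subset H_1(Q_y)$ of dimension $2a(y)$ and a nondegenerate form $\psi$ on $A$ such that $\iota_\gamma\iota_{\gamma'}\theta=\psi(\gamma,\gamma')\cdot1$ for $\gamma,\gamma'\in A$.*

*(b) $\dim\{y:a(y)=c\}\le c+\kappa$ for all $c$.*

*Let $p:Z\to Y$ be a pure-dimensional projective $Y$-scheme with a $Q$-action, an equivariant map $Z\to Y\times_TX$, and a $Q$-linearized line bundle $\mathcal L$. If $\dim Z-k>j+\kappa$, then*
$$\int_{[Z]}x\cdot\upsilon\cdot c_1(\mathcal L)^k=0\qquad\text{for all }x\in P_jH^*(X),\ \upsilon\in H^*(Y).$$

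*Proof.* We work in derived $\infty$-categories of sheaves of $\mathbb Q$-vector spaces in the analytic topology. Put $K=R\varphi_*\mathbb Q$, $K_{\le i}={}^p\tau_{\le\dim T+i}K$ and $n=\dim Z-k$.

**Step 1: the integral factors through coinvariants.** Let $q:Q\to Y$ have relative dimension $e$. Pullback along the smooth map $Y\to[Y/Q]$ has a left adjoint. The resulting monad is tensor product with the augmented algebra
$$\mathcal A_Q=Rq_!\mathbb Q[2e],$$
whose stalk at $y$ is the chain algebra of $Q_y$. Thus complexes and morphisms on $[Y/Q]$ pull back to $\mathcal A_Q$-modules and module morphisms. This is compatible with base change and with homomorphisms of groups. It is the cap-product action of [N, §7.4] and [WWY, §3.1].

In particular, $K$ is an $\mathcal A_G$-module and $f^*K$ is an $\mathcal A_Q$-module. On the cohomology of a stalk, $\gamma$ acts by $\pm\iota_\gamma$.

Pullback, multiplication by $c_1(\mathcal L)^k$, and the fundamental class give
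$$\sigma:f^*K\to Rp_*\mathbb Q_Z\to Rp_*\mathbb Q_Z[2k]\to\omega_Y[-2n],$$
where $\omega_Y$ is the dualizing complex. All three arrows descend to $[Y/Q]$, with $Q$ acting trivially on $\omega_Y$. For the first two this is the assumed equivariance. For the third, $[Z]$ is a section of the lowest cohomology sheaf of $\omega_Z$. Its two pullbacks to $Q\times_YZ$ both equal the fundamental class, so it descends.

Hence $\sigma$ is a morphism to a trivial module, and it factors through the derived coinvariants
$$\overline K=\mathbb Q_Y\otimes_{\mathcal A_Q}f^*K .$$
We may assume that $x\upsilon$ has degree $2n$. The integral is then the degree of $\sigma(x\upsilon)\in H_0(Y)$, and $x\upsilon$ lifts to $H^{2n}(Y,f^*K_{\le j})$.

**Step 2: a filtration on $\overline K$.** Regard filtered objects as sequences indexed by $\mathbb Z$, with the Day convolution product. Then $\tau_{\le\bullet}\mathcal A_G$ is a filtered algebra, and $K_{\le\bullet}$ is a filtered module over it.

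To justify this, consider bounded constructible sequences that vanish for $i\ll0$ and are constant for $i\gg0$. Those with $i$-th term in $D^{\le i}$ form a monoidal category. Those with $i$-th term in ${}^pD^{\le\dim T+i}$ form a module category over it, because $D^{\le i}\otimes{}^pD^{\le i'}\subset{}^pD^{\le i+i'}$. The two truncation towers are right adjoint to the colimit functors on these categories. The colimit functors respect tensor products, so their right adjoints carry algebras to algebras and modules to modules.

Pull back by $f$, restrict along $\tau_{\le\bullet}\mathcal A_Q\to f^*\tau_{\le\bullet}\mathcal A_G$, and set
$$\overline K_{\le\bullet}=\mathbb Q_Y\otimes_{\tau_{\le\bullet}\mathcal A_Q}f^*K_{\le\bullet}.$$
The colimit of this sequence is $\overline K$, and $f^*K_{\le j}\to\overline K$ factors through $\overline K_{\le j}$. It therefore suffices to prove
$$H^{2n}(Y,\overline K_{\le j})=0.\tag{2}$$
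The bar construction also gives the crude bound
$$\overline K_{\le i}\in D^{\le\dim T+i}\quad\text{for all }i\in\mathbb Z.\tag{3}$$

**Step 3: the stalks.** Fix $y\in Y$. By (F3), the stalks of the $K_{\le i}$ define a filtration of $H^*(X_{f(y)})$. Its associated graded space
$$\mathsf H=\bigoplus_{i,s}\mathrm{gr}_iH^s(X_{f(y)})$$
is the cohomology of $\mathrm{gr}(f^*K_{\le\bullet})_y$. Call $s-2i$ the *defect* of $\mathrm{gr}_iH^s$.

Relative hard Lefschetz gives $\mathrm{gr}_iH^s\cong\mathrm{gr}_{2\rho-i}H^{s+2\rho-2i}$. The fibre has no cohomology above degree $2\rho$. Hence all defects in $\mathsf H$ are at most $0$.

Next we show that $\mathsf H$ is free over $\Lambda A$. By Step 2, $\iota_\gamma$ lowers the filtration by one. Multiplication by $\theta$ comes from a morphism $K\to K[2]$, so it raises the filtration by at most two. Multiplication by $\eta_\gamma=\iota_\gamma\theta$ is the commutator $[\iota_\gamma,\theta]$, so it raises the filtration by at most one. For $\gamma,\gamma'\in A$,
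$$\iota_\gamma\eta_{\gamma'}+\eta_{\gamma'}\iota_\gamma=\psi(\gamma,\gamma').$$
The $\iota$'s anticommute with one another, as do the $\eta$'s. These relations pass to $\mathsf H$ and make it a module over the Clifford algebra $\mathrm{Cl}(A\oplus A^\vee)=\operatorname{End}(\Lambda A)$. Every such module is free over $\Lambda A$.

Each $\iota_\gamma$ raises the defect by one. By freeness, the top exterior power of $A$ maps $\mathsf H/A\mathsf H$ injectively into $\mathsf H$. So all defects in $\mathsf H/A\mathsf H$ are at most $-2a(y)$.

Write $H_1(Q_y)=A\oplus A'$. Stalks and associated graded objects commute with the relative tensor product. The bar spectral sequence therefore computes the cohomology of $\mathrm{gr}\,\overline K_y$ from
$$\operatorname{Tor}_l^{\Lambda H_1(Q_y)}(\mathbb Q,\mathsf H)=\operatorname{Tor}_l^{\Lambda A'}(\mathbb Q,\mathsf H/A\mathsf H).$$
By the Koszul resolution, this is a subquotient of $\operatorname{Sym}^lA'\otimes\mathsf H/A\mathsf H$. The factor $\operatorname{Sym}^lA'$ contributes $-2l$ to the total degree and $-l$ to the filtration index, so it does not change the defect. Thus $\mathrm{gr}_i\overline K_y\in D^{\le2i-2a(y)}$. Together with (3) for $i\ll0$, this gives
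$$(\overline K_{\le j})_y\in D^{\le2j-2a(y)}.$$

**Step 4: global vanishing.** The sheaf $\mathcal H^s(\overline K_{\le j})$ has nonzero stalks only where $a(y)\le j-s/2$. By (b), the closure of this set has dimension at most $j-s/2+\kappa$. Hence $H^l(Y,\mathcal H^s(\overline K_{\le j}))=0$ for $l+s>2j+2\kappa$. Since $Y$ has finite cohomological dimension, the hypercohomology spectral sequence converges. As $n>j+\kappa$, it proves (2). ∎

## 4. Proof of Theorem A

Let $Y\subset B\times S$ be the universal curve. Let $\pi:Z=\mathbb P(\mathbb F)\to M\times S$ parametrize quotients $F\twoheadrightarrow\mathcal O_x$. The map $\pi$ factors through the Fitting support $Y\times_BM$, which gives a map $p:Z\to Y$. The group $J_Y=J\times_BY$ acts on $Z$ by tensor product.

Choose a resolution $0\to\mathcal E_1\to\mathcal E_0\to\mathbb F\to0$ by vector bundles. Then $Z\subset\mathbb P(\mathcal E_0)$ is the zero scheme of $\mathcal E_1\to\mathcal O(1)$, and its expected dimension is $m+1$.

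**Lemma 4.1.** *$Z$ has pure dimension $m+1$, and $p_*\mathcal O_Z=\mathcal O_Y$.*

*Proof.* Suppose $w\ge2$, and consider a point $F\twoheadrightarrow\mathcal O_x$ with kernel $F^-$. The derivative of the defining section along the fibre of $\mathbb P(\mathcal E_0)$ has cokernel $\operatorname{Ext}^1(F,\mathcal O_x)$. The derivative along $M$ induces the natural map $\operatorname{Ext}^1(F,F)\to\operatorname{Ext}^1(F,\mathcal O_x)$. So the section is transverse provided that
$$\operatorname{Ext}^2(F,F^-)=\operatorname{Hom}(F^-,F\otimes K_S)^\vee=0.$$
Suppose that a nonzero map $F^-\to F\otimes K_S$ has image $F'$, of class $\beta'$. Stability of $F$, applied to the kernel and to $F'\otimes K_S^{-1}\subset F$, gives
$$\mu(F)\,L\cdot\beta'-1\ \le\ \chi(F')\ \le\ \mu(F)\,L\cdot\beta'+K_S\cdot\beta'.$$
The first inequality is strict unless the kernel is zero. This forces $\beta'=\beta$ and $w=1$, a contradiction.

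If $w=1$, the Hodge index theorem gives $K_S^2=1$ and $\beta=-K_S$. Then $B$ is a pencil of integral curves of arithmetic genus one. The map $Z\to Y\times_BM$ is an isomorphism away from finitely many points, over which its fibre is $\mathbb P^1$. So $Z$ again has the expected dimension.

In both cases the Koszul resolution gives $\pi_*\mathcal O_Z=\mathcal O_{Y\times_BM}$. Now use (F1) and flat base change along $Y\to B$. ∎

Put $\mathcal L=\mathcal O(n_H)\otimes\mathcal D^{-1}$ on $Z$, and let $\ell=c_1(\mathcal O(1))$. Then $c_1(\mathcal L)=n_H(\ell+\alpha)$.

**Lemma 4.2.** *There is a central extension $1\to\mathbb G_m\to Q\to J_Y\to1$ over $Y$ such that $\mathcal L$ is $Q$-linearized.*

*Proof.* Over $Y$ the universal curve has a tautological section. So over $J_Y$ there is a universal line bundle $\mathcal U$ on the curves, trivialized along this section. For some line bundle $\mathcal N$ on $J_Y\times_BM$ we have $\mathrm{act}^*\mathbb F\cong\mathbb F\otimes\mathcal U\otimes\mathcal N$. Hence $\mathrm{act}^*\mathcal O(1)\cong\mathcal O(1)\otimes\mathcal N$.

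Near a given point of $J_Y$, choose $H'\in|H|$ meeting the corresponding curve in a finite set. After shrinking the neighbourhood, $\mathcal U$ is trivial near the intersection of the curves with $H'$. Since $\mathcal D=\det R\Gamma(\mathbb F|^{\mathbf L}_{H'})$, we get $\mathrm{act}^*\mathcal D\cong\mathcal D\otimes\mathcal N^{n_H}$ over this neighbourhood.

Thus $\mathrm{act}^*\mathcal L\otimes\mathcal L^{-1}$ is trivial locally over $J_Y$. By Lemma 4.1 and flat base change, it is the pullback of a line bundle on $J_Y$. Let $Q$ be the associated $\mathbb G_m$-torsor. On flat $Y$-spaces, $Q$ represents the pairs consisting of a point $u$ of $J_Y$ and an isomorphism $\mathcal L\cong u^*\mathcal L$. Composition of pairs makes $Q$ a central extension that acts on $\mathcal L$. This is Mumford's theta group construction. ∎

Put $\theta_M=c_1(\det R\Gamma(\mathbb F))+\chi\alpha$. This class is unchanged if $\mathbb F$ is twisted by a line bundle from $M$.

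**Lemma 4.3.** *Let $y=(\Gamma,x)\in Y$. There is a subspace of $H_1(Q_y)$ of dimension $2a(\Gamma)$ on which $(\gamma,\gamma')\mapsto\iota_\gamma\iota_{\gamma'}\theta_M\in H^0(h^{-1}(\Gamma))$ is a nondegenerate form with values in the constants.*

*Proof.* Up to a universal sign, the value of $\iota_\gamma\iota_{\gamma'}\theta_M$ at $F$ is $(o^*\theta_M)(\gamma,\gamma')$, where $o:J_\Gamma\to M$ is the orbit map of $F$. We compute $o^*\theta_M$ from the family $F\otimes\mathcal U$. Here $c_1(\mathcal U)\in H^1(J_\Gamma)\otimes H^1(\Gamma)$.

Write $\Gamma=\sum m_i\Gamma_i$, and let $\widetilde\Gamma_i$ be the normalizations. In the Grothendieck group of coherent sheaves on $\Gamma$, both $F$ and $F(-H)$ equal $\sum m_i[\mathcal O_{\widetilde\Gamma_i}]$ modulo classes of points. Grothendieck–Riemann–Roch on the $\widetilde\Gamma_i$ gives
$$o^*\theta_M=-\sum m_i\theta_i ,$$
where $\theta_i$ is the pullback of the theta class of $\operatorname{Jac}(\widetilde\Gamma_i)$. This does not depend on $F$. The homomorphism $Q_y\to\prod\operatorname{Jac}(\widetilde\Gamma_i)$ is surjective. Take any subspace of $H_1(Q_y)$ that maps isomorphically onto $H_1$ of the product. ∎

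Now apply Proposition 3.1 with
$$X=M\times M,\quad T=B\times B,\quad G=J\times J,\quad\theta=\theta_M\otimes1 .$$
The maps from $Y$, $Q$ and $Z$ are the diagonal ones. Lemma 4.3 gives (a). Since $Y\to B$ has one-dimensional fibres, (1) gives (b) with $\kappa=w$. As $\dim Z-\kappa=2g$, we obtain
$$\int_{[Z]}x\,x'\,\gamma\,(\ell+\alpha)^k=0\quad\text{for }x\in P_i,\ x'\in P_j,\ \gamma\in H^*(S),\ i+j+k<2g.\tag{4}$$

Let $\mathcal M_k\subset H^*(M)\otimes H^*(S)$ consist of the classes whose Künneth components on $M$ map $P_i$ into $P_{i+k}$ for all $i$. Then $\mathcal M_k\mathcal M_{k'}\subset\mathcal M_{k+k'}$. By (4) and (F3),
$$s_{k+1}:=\pi_*\big((\ell+\alpha)^k\cap[Z]\big)\in\mathcal M_k .$$
The projective bundle formula for $Z\subset\mathbb P(\mathcal E_0)$ gives
$$1+\sum_{k\ge0}s_{k+1}=\exp\Big(\sum_{k\ge0}k!\,\mathrm{ch}^\alpha_{k+1}\Big).$$
So $s_{k+1}-k!\,\mathrm{ch}^\alpha_{k+1}$ is a combination of products $\prod\mathrm{ch}^\alpha_{k_i+1}$ with $\sum k_i<k$. By induction on $k$, we get $\mathrm{ch}^\alpha_{k+1}\in\mathcal M_k$. This is Theorem A. ∎

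## 5. Proof of Theorem B

It suffices to prove Theorem B with complex coefficients. Put $R=H^*(M\times M,\mathbb C)$, which is a commutative ring. Subscripts $1$ and $2$ refer to the two factors. For a K-theory class $\mathcal G$ of rank $r$, put
$$\mathbf e_u(\mathcal G)=\sum_ic_i(\mathcal G)u^{r-i}=u^r\exp\Big(\sum_{n\ge1}(-1)^{n-1}(n-1)!\,\mathrm{ch}_n(\mathcal G)\,u^{-n}\Big).\tag{5}$$
This expression is multiplicative in $\mathcal G$. It is a polynomial in $u$ when $\mathcal G$ is a vector bundle.

We always expand $\mathbf e_{u+t}$ in powers of $t^{-1}$, so that its coefficients are polynomials in $u$. We write $\operatorname{Res}_u$ and $\operatorname{Res}_t$ for the coefficients of $u^{-1}$ and $t^{-1}$. Differentials are taken with respect to $u$. By (F2),
$$\Delta=\operatorname{Res}_t\mathbf e_t(V).\tag{6}$$

### 5.1. Restriction to an elliptic curve

Fix a smooth curve $E\in|-K_S|$, and put $\Phi=\mathbb F|^{\mathbf L}_{M\times E}$. On each copy of $E$, this complex has rank $0$ and degree $w$. It is not a sheaf when the support of $F$ contains $E$. A derived equivalence removes this difficulty.

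**Lemma 5.1.** *There are an elliptic curve $\widehat E$ and a Fourier–Mukai equivalence $\Theta:D^b(E)\to D^b(\widehat E)$ with the following properties.*

1. *The image of a skyscraper sheaf has rank $r_0>0$ and degree $-d_0<0$.*
2. *$\mathcal W=\Theta(\Phi)$ is a vector bundle of rank $N=wr_0$ on $M\times\widehat E$.*
3. *There is a morphism $M'\to M$ from a smooth variety, with $H^*(M)\to H^*(M')$ injective, and an exact sequence*
$$0\to\mathcal W\to\mathcal O^N\to\mathcal T\to0$$
*on $M'\times\widehat E$, where $\mathcal T$ is flat over $M'$ and has finite support over $M'$.*

*Proof.* Let $\mu=\chi/(L\cdot\beta)$. Choose coprime integers $r_0>0$ and $s_0$ with
$$\mu\,(L\cdot E)-K_S^2<s_0/r_0<\mu\,(L\cdot E).$$
The moduli space $\widehat E$ of stable bundles of rank $r_0$ and degree $s_0$ on $E$ is an elliptic curve. The dual of its universal bundle defines an equivalence $\Theta$ ([At], [Br, §3]).

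By Grothendieck duality, the derived fibre of $\Theta(\Phi)$ at $(F,A)$ is
$$R\mathrm{Hom}_E(A,F|^{\mathbf L}_E)=R\mathrm{Hom}_S(A,F\otimes K_S)[1].$$
The sheaves $A$ and $A\otimes K_S^{-1}$ are stable on $S$, and $\mu(A)<\mu<\mu(A\otimes K_S^{-1})$. So $\operatorname{Hom}(A,F\otimes K_S)$ and $\operatorname{Ext}^2(A,F\otimes K_S)=\operatorname{Hom}(F,A)^\vee$ both vanish. This proves (2).

Fix a reduced divisor $\Sigma\subset\widehat E$ of degree $m+2$. Compose $\Theta$ with tensor product by a very negative line bundle. Then (1) holds, and $H^1(\mathcal W_F^\vee(-\Sigma))=0$ for all $F\in M$.

The spaces $\operatorname{Hom}(\mathcal W_F,\mathcal O^N)$ now form a vector bundle over $M$. Let $M'$ be its open subset of injective maps. Evaluation along $\Sigma$ is surjective, and a non-injective map has zero determinant at every point of $\Sigma$. So the complement of $M'$ has codimension at least $m+2$. This proves (3). ∎

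### 5.2. Relations from Quot schemes

Let $\mathrm{Quot}_{k,d}$ parametrize the subsheaves $\mathcal S\subset\mathcal O_{\widehat E}^N$ of rank $k$ and degree $-d$. It has a virtual class, with virtual tangent bundle $R\mathrm{Hom}(\mathcal S,\mathcal O^N/\mathcal S)$ [MO].

On $\mathrm{Quot}_{k,d}\times M'\times M$, the complex $R\mathrm{Hom}(\mathcal S,\mathcal T)$ is a vector bundle. Its tautological section vanishes precisely where $\mathcal S\subset\mathcal W_1$. Define
$$I_{k,d}(t)=\int_{[\mathrm{Quot}_{k,d}]^{\rm vir}}c_{\rm top}\big(R\mathrm{Hom}(\mathcal S,\mathcal T)\big)\cdot\mathbf e_t\big(R\mathrm{Hom}(\mathcal S,\mathcal W_2)\big).$$
Since $[\mathcal T]=[\mathcal O^N]-[\mathcal W_1]$, the coefficients of $I_{k,d}$ lie in the subring $R\subset H^*(M'\times M,\mathbb C)$. We have $I_{0,0}=1$, and $I_{k,d}=0$ for $k>N$.

**Proposition 5.2.** *If $0<k<N$, then $\mathbf e_t(V)\,I_{k,d}(t)$ is a polynomial in $t$.*

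*Proof.* On the zero scheme $\{\mathcal S\subset\mathcal W_1\}$ there is a morphism of perfect complexes
$$R\mathrm{Hom}_S(\mathbb F_1,\mathbb F_2)\to R\mathrm{Hom}_E(\Phi_1,\Phi_2)\cong R\mathrm{Hom}_{\widehat E}(\mathcal W_1,\mathcal W_2)\to R\mathrm{Hom}_{\widehat E}(\mathcal S,\mathcal W_2).$$
We claim that its cone is a vector bundle. At each point, the source and target have cohomology only in degrees $0$ and $1$. So we must check injectivity in degree $0$ and surjectivity in degree $1$.

A nonzero map $F_1\to F_2$ is an isomorphism. It induces an isomorphism $\mathcal W_1\to\mathcal W_2$, which is nonzero on $\mathcal S$ because $k>0$. This proves injectivity.

The map $\operatorname{Ext}^1(\mathcal W_1,\mathcal W_2)\to\operatorname{Ext}^1(\mathcal S,\mathcal W_2)$ is surjective because $\widehat E$ is a curve. There is also an exact sequence
$$\operatorname{Ext}^1_S(F_1,F_2)\to\operatorname{Ext}^1_E(\Phi_1,\Phi_2)\to\operatorname{Ext}_S^2(F_1,F_2\otimes K_S)=\operatorname{Hom}(F_2,F_1)^\vee .$$
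This proves surjectivity when $F_1\not\cong F_2$.

Suppose $F_1=F_2=F$. The image of $\operatorname{Ext}^1(F,F)$ in $\operatorname{Ext}^1(\Phi_F,\Phi_F)$ has codimension at most one. It consists of traceless classes, because $H^1(S,\mathcal O_S)=0$. Under Serre duality, its annihilator is therefore $\mathbb C\cdot\mathrm{id}\subset\operatorname{Hom}(\Phi_F,\Phi_F)$.

By Serre duality on $E$, a functional on $\operatorname{Ext}^1(\Theta^{-1}\mathcal S,\Phi_F)$ is a map $\Phi_F\to\Theta^{-1}\mathcal S$. If the functional kills the image of $\operatorname{Ext}^1(F,F)$, then the composite $\Phi_F\to\Theta^{-1}\mathcal S\to\Phi_F$ is a scalar. Applying $\Theta$ gives a scalar endomorphism of $\mathcal W_F$ with image in $\mathcal S$. Since $k<N$, this endomorphism is zero. As $\mathcal S\to\mathcal W_F$ is injective, the functional is zero. This proves the claim.

The cone has class $V+R\mathrm{Hom}(\mathcal S,\mathcal W_2)$. So the coefficients of the negative powers of $t$ in $\mathbf e_t(V)\,\mathbf e_t(R\mathrm{Hom}(\mathcal S,\mathcal W_2))$ restrict to zero on the zero scheme. The top Chern class of $R\mathrm{Hom}(\mathcal S,\mathcal T)$ is supported on that scheme, and hence annihilates them. ∎

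### 5.3. Evaluation of the integrals

Let $v$ be a numerical K-theory class on $\widehat E$, written as (rank, degree). Put
$$\mathsf Y_v(u)=\frac{\mathbf e_{u+t}(R\mathrm{Hom}(v,\mathcal W_2))}{\mathbf e_u(R\mathrm{Hom}(v,\mathcal W_1))}\in R[u^{\pm1}]((t^{-1})).$$
Then $\mathsf Y_{v+v'}=\mathsf Y_v\mathsf Y_{v'}$. In particular, $\mathsf Y_{(n,-d)}=\mathsf B^n\mathsf A^d$, where, for a point $o\in\widehat E$,
$$\mathsf B=\frac{\mathbf e_{u+t}(R\Gamma\mathcal W_2)}{\mathbf e_u(R\Gamma\mathcal W_1)},\qquad\mathsf A=\frac{\mathbf e_{u+t}(\mathcal W_2|_o)}{\mathbf e_u(\mathcal W_1|_o)} .$$

**Proposition 5.3.** *As power series in $x$ and $y$,*
$$\sum_{k,d}(-1)^{k+(k-1)d}I_{k,d}\,x^ky^d=\exp\Big(\sum_{n\ge1,\ d\ge0}\frac{x^ny^d}{n}\operatorname{Res}_u\mathsf B^n\mathsf A^d\,\mathrm d\log\mathsf A\Big).\tag{7}$$

*Proof.* Let a torus act on $\mathcal O^N$ with weights $-\lambda_1,\dots,-\lambda_N$, and trivially on $\mathcal T$ and $\mathcal W_2$. Each $t$-coefficient of the equivariant integral is a polynomial in $\lambda$. We compute it by virtual localization [GP] at distinct nonzero complex numbers $\lambda_i$, and then set $\lambda=0$.

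*Fixed loci.* The fixed subsheaves are $\bigoplus_{i\in I}\mathcal O(-D_i)$ with $|I|=k$. The fixed loci are the products of symmetric powers $\prod_{i\in I}\widehat E^{(d_i)}$ with $\sum d_i=d$, carrying their usual fundamental classes [MO]. The virtual normal bundle is
$$\sum_{i\in I}\sum_{j\ne i}R\Gamma(\mathcal O(D_i))_{\lambda_i-\lambda_j}-\sum_{i,j\in I,\ i\ne j}R\Gamma(\mathcal O(D_i-D_j))_{\lambda_i-\lambda_j},$$
where subscripts denote weights. By Serre duality on $\widehat E$, the terms $(i,j)$ and $(j,i)$ of the second sum together have Euler class $(-1)^{d_i-d_j}$. The second sum thus contributes the sign $(-1)^{(k-1)d}$. The rest of the integral is a product over $i\in I$.

*One factor.* On $\widehat E^{(d)}$, let $\eta=c_1(\mathcal O(D)|_o)$ and let $\vartheta$ be the pullback of the point class of $\operatorname{Pic}^d(\widehat E)$. Then $\vartheta^2=0$, and $\int\eta^d=\int\eta^{d-1}\vartheta=1$ for $d\ge1$. Also $\mathrm{ch}\,R\Gamma(\mathcal O(D))=e^\eta(d-\vartheta)$.

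Let $\mathcal G$ be one of $\mathcal O$, $\mathcal T$, $\mathcal W_2$. Since $H^{\rm odd}(M)=0$, the class $\mathrm{ch}(\mathcal G)$ has no Künneth component in $H^1(\widehat E)$. Therefore
$$\mathrm{ch}\,R\Gamma(\mathcal G(D))=e^\eta\,\mathrm{ch}(R\Gamma\mathcal G)+\big((d-1)e^\eta+e^{\eta-\vartheta}\big)\mathrm{ch}(\mathcal G|_o).$$
Put $\mathsf b_{\mathcal G}=\mathbf e_u(R\Gamma\mathcal G)$ and $\mathsf a_{\mathcal G}=\mathbf e_u(\mathcal G|_o)$, with restriction taken in K-theory. Then
$$\mathbf e_\lambda\big(R\Gamma(\mathcal G(D))\big)=\mathsf b_{\mathcal G}\,\mathsf a_{\mathcal G}^d\,\big(1-\vartheta\,\mathsf a_{\mathcal G}'/\mathsf a_{\mathcal G}\big)\Big|_{u=\lambda+\eta}.\tag{8}$$

Set
$$\Psi=\frac{u^N\mathsf A}{\prod_{j=1}^N(u-\lambda_j)},\qquad\mathsf G_i=(u-\lambda_i)\Psi .$$
By (8), the factor indexed by $i$, with $d_i=d$, is
$$[\eta^d]\ \mathsf B\,\mathsf G_i^d\,\big(1-\eta\,\mathsf G_i'/\mathsf G_i\big)\big|_{u=\lambda_i+\eta}=-\operatorname{Res}_{u=\lambda_i}\mathsf B\,\Psi^d\,\mathrm d\log\Psi .$$

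*Summation.* Let $u_i(y)=\lambda_i+O(y)$ solve $u-\lambda_i=y\,\mathsf G_i(u)$. For any $\phi$ regular at $\lambda_i$, the Lagrange–Bürmann formula states that
$$-\sum_{d\ge0}y^d\operatorname{Res}_{u=\lambda_i}\phi\,\Psi^d\,\mathrm d\log\Psi=\phi(u_i(y)).$$
Apply it with $\phi=\mathsf B$, and then with $\phi=\mathsf B^n$. The equivariant version of the left side of (7) becomes
$$\prod_{i=1}^N\big(1-x\,\mathsf B(u_i(y))\big)=\exp\Big(\sum_{n\ge1,\ d\ge0}\frac{x^ny^d}{n}\sum_i\operatorname{Res}_{u=\lambda_i}\mathsf B^n\Psi^d\,\mathrm d\log\Psi\Big).$$

*The limit $\lambda=0$.* We check that $\mathsf B^n\Psi^d\,\mathrm d\log\Psi$ has no pole at $u=0$. Such a pole could only come from $\mathsf a_{\mathcal T}$ and $\mathsf b_{\mathcal T}$.

Formula (8) also holds, with $\eta=0$, for the normalized Poincaré bundle over $\operatorname{Pic}^d(\widehat E)$ in place of $\mathcal O(D)$. For $\mathcal G=\mathcal T$ its left side is a polynomial, because $\mathcal T$ is flat with finite support over $M'$. Hence $\mathsf b_{\mathcal T}$, $\mathsf b_{\mathcal T}\mathsf a_{\mathcal T}^d$ and $\mathsf b_{\mathcal T}\mathsf a_{\mathcal T}^{d-1}\mathsf a'_{\mathcal T}$ are polynomials in $u$. Since $n\ge1$, there is no pole at $0$.

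For each $t$-coefficient, the sum of the residues at the $\lambda_i$ is therefore the coefficient of $u^{-1}$ in the expansion at $u=\infty$. This coefficient is a polynomial in $\lambda$. At $\lambda=0$ we have $\Psi=\mathsf A$, which gives (7). ∎

### 5.4. Returning to $E$

Identify the numerical K-groups of $E$ and $\widehat E$ by $\Theta$. This preserves the Euler form $\langle(r,e),(r',e')\rangle=re'-r'e$.

Let $v\ne0$. The function $v'\mapsto\operatorname{Res}_u\mathsf Y_v\,\mathrm d\log\mathsf Y_{v'}$ is additive. It vanishes at $v'=v$, because $\mathrm d\mathsf Y_v$ has no residue. So there is a unique $j_v\in R((t^{-1}))$ with
$$\operatorname{Res}_u\mathsf Y_v\,\mathrm d\log\mathsf Y_{v'}=\langle v',v\rangle\,j_v\quad\text{for all }v'.\tag{9}$$
The exponent in (7) is $\sum x^ny^dj_{(n,-d)}$.

From now on we write classes as (rank, degree) on $E$. Since $R\mathrm{Hom}(\Theta v,\mathcal W)=R\mathrm{Hom}(v,\Phi)$, we have $\mathsf Y_{(r,e)}=\mathsf U^r\mathsf W^e$, where, for a point $o'\in E$,
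$$\mathsf U=\frac{\mathbf e_{u+t}(R\Gamma\Phi_2)}{\mathbf e_u(R\Gamma\Phi_1)},\qquad\mathsf W=\frac{\mathbf e_u(\Phi_1|_{o'})}{\mathbf e_{u+t}(\Phi_2|_{o'})} .$$
Write $z^rq^e$ for the monomial $x^ny^d$ attached to the class $(r,e)$. Thus $q=x^{r_0}y^{d_0}$. Because $r_0,d_0>0$, for fixed $r$ the conditions $n\ge1$ and $d\ge0$ say that $e\ge e_r$ for some integer $e_r$. Moreover $e_0=1$.

The exponent in (7) is therefore $\sum_rz^r\sigma_r$, where $\sigma_r=\sum_{e\ge e_r}q^ej_{(r,e)}$. Use (9) with $v'=(0,1)$ if $r\ne0$, and with $v'=(1,0)$ if $r=0$. Since $\operatorname{Res}_u\mathrm d\log\mathsf U=-w$, we obtain
$$\sigma_r=-\frac1r\operatorname{Res}_u\mathsf U^r\,\frac{(q\mathsf W)^{e_r}}{1-q\mathsf W}\,\mathrm d\log\mathsf W\qquad(r\ne0),\tag{10}$$
$$\sigma_0=w\log(1-q)-\operatorname{Res}_u\log\Big(1-\frac{q(\mathsf W-1)}{1-q}\Big)\,\mathrm d\log\mathsf U.\tag{11}$$

Let $\mathcal Z(q)$ be the coefficient of $z^0$ in $\exp(\sum_rz^r\sigma_r)$. By (7),
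$$\mathcal Z(q)=1+\sum_{j=1}^w\pm I_{jr_0,\,jd_0}\,q^j .$$
Proposition 5.2 applies to the terms with $0<j<w$. Together with (6), it gives
$$\operatorname{Res}_t\,\mathbf e_t(V)\,\mathcal Z(q)=\Delta+q^w\Delta'\quad\text{for some }\Delta'\in R.\tag{12}$$

### 5.5. Counting Chern degrees

First replace $\mathrm{ch}(\mathbb F_i)$ by $\mathrm{ch}(\mathbb F_i)e^{\alpha_i}$ in $\mathbf e_t(V)$, $\mathsf U$ and $\mathsf W$. This amounts to the substitutions $u\mapsto u+\alpha_1$ and $t\mapsto t+\alpha_2-\alpha_1$. Translations by nilpotent elements preserve residues, so (12) remains true. We use these normalized expressions from now on.

Give $R$ the tensor product of the two Chern filtrations. For $p\ge0$, put
$$R^p=\bigoplus_nC_{n-p}H^{2n}(M\times M,\mathbb C).$$
This is a finite decreasing filtration of the subring $R^0$, and $R^pR^{p'}\subset R^{p+p'}$. The ideal $R^1$ of $R^0$ consists of classes of positive degree. Since $m-(w-1)=2g$, Theorem B is the assertion that $\Delta\in R^{w-1}$.

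Grothendieck–Riemann–Roch gives three facts about the normalized Chern characters.

- The class $\mathrm{ch}_n(V)$ is a combination of classes $c_k(\gamma)\otimes c_{k'}(\gamma')$ with $k+k'\le n$. So it lies in $R^0$.
- We have $\mathrm{ch}_n(R\Gamma\Phi)=c_n([E])\in C_nH^{2n}(M)$.
- The class $\Phi|_{o'}$ has rank zero, and $\mathrm{ch}_n(\Phi|_{o'})=c_{n-1}(\mathrm{pt})\in C_{n-1}H^{2n}(M)$ for $n\geq1$.

By (5), the coefficients of $\mathbf e_t(V)$, $\mathsf U^{\pm1}$ and $\mathrm d\log\mathsf U$ lie in $R^0$. The coefficients of $\mathsf W^{\pm1}-1$ and $\mathrm d\log\mathsf W$ lie in $R^1$.

Put $\varepsilon=1-q$, and consider the ring
$$\mathcal B=\sum_{p\ge0}\varepsilon^{-p}R^p[q^{\pm1}].$$
We have the finite expansion
$$\frac{\mathrm d\log\mathsf W}{1-q\mathsf W}=\sum_{p\ge1}\varepsilon^{-p}\,q^{p-1}(\mathsf W-1)^{p-1}\,\mathrm d\log\mathsf W .$$
By (10), it follows that $\sigma_r\in\mathcal B((t^{-1}))$ for $r\ne0$. Expanding the logarithm in (11) shows likewise that $\sigma_0-w\log\varepsilon\in\mathcal B((t^{-1}))$. All these series have coefficients of positive cohomological degree, so any product of more than $2m$ of them vanishes.

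Moreover $\sigma_r=0$ for $r\ll0$. Indeed, for $r<0$ the series $\mathsf U^r$ is divisible by $u^{w|r|-m}$, whereas $\mathsf W^e\,\mathrm d\log\mathsf W$ has a pole of order at most $m+1$ at $u=0$ for every $e$.

Consequently $\varepsilon^{-w}\mathcal Z(q)$ is a finite linear combination of finite products of these series. By (12),
$$\Delta+q^w\Delta'\in\varepsilon^w\mathcal B .$$
Now expand in powers of $\varepsilon$. For $i\le w$, the coefficient of $\varepsilon^i$ in an element of $\varepsilon^w\mathcal B$ lies in $R^{w-i}$. Taking $i=0$ and $i=1$ gives
$$\Delta+\Delta'\in R^w,\qquad w\Delta'\in R^{w-1}.$$
Hence $\Delta\in R^{w-1}$. This proves Theorem B and completes the proof of the Main Theorem. ∎
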